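\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\gen}{gen}
\newcommand{\R}{\mathbb R}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cB}{\mathcal B}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\cG}{\mathcal G}

\title[Diameter-free Vinogradov estimate]{Diameter-free Vinogradov estimate and lossless decoupling for curves in $\mathbb R^k$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The quadratic Vinogradov mean value estimate was recently extended to arbitrary finite sets of real numbers, with a loss depending only on their cardinality. We prove this in every degree $k$. We also show that $\ell^2$ decoupling for nondegenerate curves in $\mathbb R^k$ holds without any loss when $2\le p<k(k+1)$.
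\end{abstract}
\maketitle

\section{Introduction}
Let $X$ be a finite set of real numbers, and let $J_{s,k}(X)$ be the number of solutions in $X^{2s}$ of the system
\[
x_1^j+\dots+x_s^j=y_1^j+\dots+y_s^j,\qquad j=1,\dots,k.
\]
The \textit{diameter-free Vinogradov problem} asks whether
\begin{equation}\label{conj}
J_{s,k}(X)\le C(\#X)^{\epsilon}\big((\#X)^s+(\#X)^{2s-k(k+1)/2}\big)
\end{equation}
for every $\epsilon>0$, with $C$ depending only on $s,k,\epsilon$. In other words, it asks whether arithmetic progressions have essentially the largest number of solutions among all sets of a given size.

For $X=\{1,\dots,N\}$, \eqref{conj} is the main conjecture in Vinogradov's mean value theorem. It was proved by Wooley \cite{W1} for $k=3$ and by Bourgain, Demeter and Guth \cite{BDG} for $k\ge4$. Other proofs were given by Wooley \cite{W2} and by Guo, Li, Yung and Zorin-Kranich \cite{GLYZ}. Decoupling applies to a general set $X$ as well, but the loss is then a small power of the ratio of the diameter of $X$ to its smallest gap, and this ratio is not controlled by $\#X$. Bourgain and Demeter \cite{BD} asked for \eqref{conj} when $k=2$. After partial results, see Mudgal \cite{Mu}, that case was settled this year by Cushman, Demeter and Wu \cite{CDW}. An analogue for algebraic surfaces in $\R^3$ is due to Jing and Wu \cite{JW}.

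To our knowledge the problem has remained open for every $k\ge3$. We solve it in all degrees, and below the critical number of variables we also remove the $\epsilon$.

\begin{thm}\label{thm:V}
Let $k\ge2$, $s\ge1$ and $\epsilon>0$. For every finite set $X\subset\R$,
\[
J_{s,k}(X)\le
\begin{cases}
C_k(\#X)^s, & s<k(k+1)/2,\\
C_{k,\epsilon}(\#X)^{2s-k(k+1)/2+\epsilon}, & s\ge k(k+1)/2.
\end{cases}
\]
\end{thm}

This follows from a decoupling theorem. Put $p_k=k(k+1)$. For $A\ge1$ let $\cG_k(A)$ be the class of $C^{k+1}$ curves $\gamma:[0,1]\to\R^k$ with
\[
|\gamma^{(j)}|\le A\quad(1\le j\le k+1),\qquad |\det(\gamma',\dots,\gamma^{(k)})|\ge A^{-1}.
\]
The basic example is the moment curve $\Gamma(t)=(t,t^2,\dots,t^k)$. For an interval $I\subset[0,1]$ with left endpoint $t_I$, let $L_I$ be the matrix with columns $|I|^j\gamma^{(j)}(t_I)/j!$, $1\le j\le k$, and define the box
\[
\theta_A(I)=\gamma(t_I)+L_I[-A,A]^k .
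\]
By the \textit{spectrum} of a function we mean the support of its Fourier transform.

\begin{thm}\label{thm:D}
Let $\gamma\in\cG_k(A)$, and let $\cJ$ be a set of dyadic subintervals of $[0,1]$ of the same length. Suppose that $f_J\in L^p(\R^k)$ has spectrum in $\theta_A(J)$ for each $J\in\cJ$. Then
\begin{equation}\label{dec}
\Big\|\sum_{J\in\cJ}f_J\Big\|_p\le \mathbf C\Big(\sum_{J\in\cJ}\|f_J\|_p^2\Big)^{1/2},
\end{equation}
where
\begin{enumerate}
\item[(i)] $\mathbf C=C_{k,p,A}$ if $2\le p<p_k$;
\item[(ii)] $\mathbf C=C_{k,\epsilon,A}(\#\cJ)^\epsilon$, for any $\epsilon>0$, if $p=p_k$.
\end{enumerate}
\end{thm}

The theorem of \cite{BDG} gives \eqref{dec} with $\mathbf C=C_\epsilon\delta^{-\epsilon}$, where $\delta$ is the length of the intervals. Estimates with no loss were recently obtained for the integer parabola by Deng, Fan, Guo, Guo and Luo \cite{DFGGL}, for parabola decoupling by Du \cite{Du}, and for positively curved hypersurfaces in \cite{Hyp}. Among curves these concern $k=2$. The set $\{1,\dots,N\}$ shows that the exponents in Theorem \ref{thm:V} and the threshold $p_k$ are sharp. Some loss is necessary in (ii) when $k=2$, see \cite{Bo}. We do not decide whether it is necessary when $k\ge3$.

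Our argument resembles the device by which Cho and Lee \cite{CL} extended Guth's argument \cite{Gu} to the hyperbolic paraboloid. There the usual separation of two caps is too weak for the bilinear estimate. They therefore exclude from the \textit{broad function} the points dominated by a whole strip, treat the strips by induction, and are left with caps separated in two coordinates. In our problem separation in position is again too weak, because different parts of $\cJ$ may branch at unrelated scales. So we give each $J\in\cJ$ a second coordinate, the range of scales at which the part of $\cJ$ around $J$ breaks up. We divide $\cJ$ into \textit{strips} in this coordinate and a \textit{wall}. A single strip is treated by induction, two different strips satisfy a good bilinear estimate, and on each piece of the wall the branching takes place at a common scale. This scheme parallels that of \cite{CL}; none of the estimates there is used.

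On the wall we pass to a limiting branching function, as is common in fractal geometry (see for instance \cite{KS}). Where this function is constant we gain from an orthogonality of the kind used in the high-low method \cite{GMW}. Where it increases we use the bilinear iteration of \cite{GLYZ}, which goes back to \cite{W2}.

Section 2 contains elementary facts about boxes and square functions. In Section 3 we introduce the broad function and reduce both theorems to an estimate at the exponent $p_k$. That estimate is proved in Section 4.

We write $a\lesssim b$ or $a=O(b)$ if $a\le Cb$, and $a\sim b$ if $a\lesssim b\lesssim a$. Constants may depend on $k,p,A,\epsilon$, but never on the number or the length of the intervals. A dyadic interval $I=[j2^{-a},(j+1)2^{-a})$ has \textit{generation} $\gen I=a$.

\section{Boxes and square functions}
For an interval $R\subset[0,1]$ define the rescaled curve
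\[
\gamma_R(t)=L_R^{-1}\big(\gamma(t_R+|R|t)-\gamma(t_R)\big),\qquad 0\le t\le1.
\]
The affine map $\zeta\mapsto L_R^{-1}(\zeta-\gamma(t_R))$ carries the boxes of $\gamma$ over subintervals of $R$ onto the corresponding boxes of $\gamma_R$. The curves $\gamma_R$ and $\Gamma$ have the same Taylor polynomial of order $k$ at $0$. Since $\|L_R^{-1}\|\lesssim|R|^{-k}$,
\begin{equation}\label{resc}
\sup|\gamma_R^{(k+1)}|\lesssim|R|\sup|\gamma^{(k+1)}|.
\end{equation}

Fix a small $c_0=c_0(k)>0$. We call $\gamma$ a \textit{model curve} if it has the same Taylor polynomial of order $k$ at $0$ as $\Gamma$ and $|\gamma^{(k+1)}|\le c_0$. A model curve and all its rescalings are within $O(c_0)$ of $\Gamma$ in $C^{k+1}$.

A \textit{configuration} is a model curve together with a set $\cJ$ of dyadic intervals of one generation $n$. A family $f_J\in L^p$, $J\in\cJ$, is \textit{admissible} if $f_J$ has spectrum in $\theta_2(J)$. For $\cB\subset\cJ$ and $\gen I\le n$ we put
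\[
f_{\cB}=\sum_{J\in\cB}f_J,\qquad m(\cB)=\sum_{J\in\cB}\|f_J\|_p^2,\qquad \cB(I)=\{J\in\cB:J\subset I\}.
\]
We say that $\cB$ \textit{occupies} $I$ if $\cB(I)\ne\emptyset$. Let $D_p(\cB)$ be the least constant with $\|f_\cB\|_p\le D_p(\cB)m(\cB)^{1/2}$ for all admissible families. It increases with $\cB$ and is at most $(\#\cB)^{1/2}$.

Fix a function $\omega\sim(1+|x|)^{-k-1}$ with spectrum in the unit ball. For an invertible matrix $L$ let $\omega_L(x)=|\det L|\,\omega(L^Tx)$. Throughout, $\psi$ denotes a nonzero Schwartz function with spectrum in the unit ball.

\begin{prop}\label{prop:basic}
The following hold. In \textup{(4)} and \textup{(5)} we assume that $k\ge2$ and that the curve is a model curve.
\begin{enumerate}
\item If $\gamma\in\cG_k(A)$ and $J\subset I$, then $\theta_A(J)+B(0,A|I|^k)\subset\theta_C(I)$.
\item In the setting of Theorem \ref{thm:D}, \eqref{dec} holds with $\mathbf C\lesssim\sup D_p(\cJ')$, the supremum being over configurations with $\#\cJ'\le\#\cJ$.
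\item Let $q\ge1$ and let $h\in L^p$ have spectrum in a translate of $L[-A,A]^k$. Then $W=|h|^q*\omega_L$ satisfies
\[
|h|^q\lesssim W,\qquad W(x+y)\lesssim(1+|L^Ty|)^{k+1}W(x).
\]
\item Let $p\ge4$ and $\gen I'=b\le n$. If $h\in L^p$ has spectrum in $\theta_A(I')$, then
\[
\int|f_\cB|^2|h|^{p-2}\lesssim\Big\|\sum_{\gen I=b}|f_{\cB(I)}|^2\Big\|_{p/2}\|h\|_p^{p-2}.
\]
\item If $h_I\in L^4$ has spectrum in $\theta_A(I)$ for each $I$ of generation $b$, then $\|\sum_Ih_I\|_4\lesssim\|(\sum_I|h_I|^2)^{1/2}\|_4$.
\end{enumerate}
\end{prop}

\noindent These facts are standard, and (5) is the estimate of Fefferman and C\'ordoba \cite{Fe,Co}. We verify them in the Appendix. The next lemma gives a gain over the triangle inequality when no interval carries much of $m$.

\begin{lem}\label{lem:sq}
Let $k\ge2$, $p\ge4$, $b\le n$ and $m(\cB)\le1$. Suppose that $m(\cB(I))\le u$ and $D_p(\cB(I))\le Q$ whenever $\gen I=b$. If $\varphi_I$ are positive measures of mass $O(1)$, then
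\[
\Big\|\sum_{\gen I=b}|f_{\cB(I)}|^2*\varphi_I\Big\|_{p/2}\lesssim1+Q^2u^{1/(p-2)}.
\]
\end{lem}
\begin{proof}
Let $\delta=2^{-n}$ and denote the frequency variable by $w$. Write $|f_{\cB(I)}|^2*\varphi_I=g_I^0+g_I$, where $g_I^0$ is obtained by a smooth cutoff in $w_1/\delta$ which equals $1$ for $|w_1|\le\delta$ and $0$ for $|w_1|\ge2\delta$. Only the products $f_J\overline{f_{J'}}$ with $\dist(J,J')\lesssim\delta$ contribute to $g_I^0$. Hence $\sum_I\|g_I^0\|_{p/2}\lesssim m(\cB)\le1$.

Put $\sigma_I=\gamma_2'(t_I)/\gamma_1'(t_I)$, so that $|\gamma_2'-\sigma_I\gamma_1'|\lesssim|I|$ on $I$. If $J,J'\subset I$ and $w\in\theta_2(J)-\theta_2(J')$, then
\[
|w_2-\sigma_Iw_1|\lesssim|I|(|t_J-t_{J'}|+\delta)\lesssim|I|(|w_1|+\delta).
\]
So $g_I$ has spectrum in the double sector
\[
\Sigma_I=\{w:|w_2-\sigma_Iw_1|<C|I||w_1|\}.
\]
As $(\gamma_2'/\gamma_1')'\sim1$, these sectors have bounded overlap. The Fourier projection $P_I$ onto $\Sigma_I$ is a sum of two products of half-space projections, so it is bounded on $L^p$ uniformly in $I$. Thus the operator $(h_I)\mapsto\sum_IP_Ih_I$ is bounded from $\ell^2(L^2)$ to $L^2$ and from $\ell^1(L^p)$ to $L^p$. By interpolation it is bounded from $\ell^q(L^{p/2})$ to $L^{p/2}$, where $1/q=1-1/(p-2)$. Since $P_Ig_I=g_I$ and $\|g_I\|_{p/2}\lesssim Q^2m(\cB(I))$,
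\[
\Big\|\sum_Ig_I\Big\|_{p/2}\lesssim Q^2\Big(\sum_Im(\cB(I))^q\Big)^{1/q}\le Q^2u^{1/(p-2)}.\qedhere
\]
\end{proof}

\section{Reduction and the broad function}
We begin by deducing Theorem \ref{thm:V} from Theorem \ref{thm:D}. The system is invariant under translations and dilations of $X$, so we may assume $X\subset[0,1)$. Take $n$ so large that the points of $X$ lie in different intervals of generation $n$. If $J$ is the interval containing $t\in X$, let
\[
f_J(x)=e^{2\pi ix\cdot\Gamma(t)}\psi(\rho x).
\]
For small $\rho>0$ this has spectrum in $\theta_C(J)$, and expanding the power gives
\[
\Big\|\sum_Jf_J\Big\|_{2s}^{2s}=J_{s,k}(X)\rho^{-k}\|\psi\|_{2s}^{2s}.
\]
So \eqref{dec} with $p=2s$ gives the cases $s\le k(k+1)/2$. The others follow from $J_{s+1,k}(X)\le(\#X)^2J_{s,k}(X)$.

For real $N\ge1$ let $D(N)$ be the supremum of $D_{p_k}(\cJ)$ over all configurations, of any generation, with $\#\cJ\le N$. By (2) of Proposition \ref{prop:basic}, part (ii) of Theorem \ref{thm:D} is a consequence of the following.

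\begin{thm}\label{thm:crit}
For every $\epsilon>0$ we have $D(N)\le C_\epsilon N^\epsilon$.
\end{thm}

In the rest of this section we construct the broad function and use it to derive part (i) from part (ii). The same construction will be used in Section 4.

Let $k\ge2$, $p\ge4$, and fix a configuration. Take an integer $K\ge2$, numbers $0<v<u<1$, and a measure $\mu$ on $\cJ$ with $\mu(\cJ)\le1$ and $0<\mu(\{J\})\le v$ for all $J$. Let $I_a(J)$ be the interval of generation $a$ containing $J$, and put
\[
a_-(J)=\min\{a:\mu(\cJ(I_a(J)))\le u\},\quad a_+(J)=\min\{a:\mu(\cJ(I_a(J)))\le v\}.
\]
The range $[a_-(J),a_+(J)]\subset[0,n]$ is the second coordinate of $J$. We cut the axis of generations at $z_0=-1$ and at
\[
z_i=\min\{z:\mu(\{J:a_-(J)\le z\})\ge i\mu(\cJ)/K\},\qquad1\le i\le K.
\]
Then $\cJ$ is the disjoint union of the \textit{strips} $\cO_i$ and the pieces $\cW_i$ of the \textit{wall}, $1\le i\le K$, defined by
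\begin{align*}
\cO_i&=\{J:z_{i-1}<a_-(J)\le a_+(J)<z_i\},\\
\cW_i&=\{J:z_{i-1}<a_-(J)\le z_i\le a_+(J)\}.
\end{align*}
They have the following properties.
\begin{enumerate}
\item[(a)] $\mu(\cO_i)\le1/K$.
\item[(b)] If $\gen I=z_i$, then $\mu(\cO_i(I))\le v$. If $j>i$, then $\cO_j$ occupies at most $1/u$ intervals of generation $z_i$.
\item[(c)] $\cW_i$ occupies at most $2/v$ intervals $I$ of generation $z_i$, and $\mu(\cW_i(I))\le u$ for each of them.
\end{enumerate}
Indeed, (a) comes from the choice of the cuts. An interval $I$ of generation $z_i$ occupied by $\cO_j$, $j>i$, has $\mu(\cJ(I))>u$. One occupied by $\cW_i$ is either $[0,1)$ or has a parent $I^+$ with $\mu(\cJ(I^+))>v$. The remaining assertions restate the definition of $a_\pm$.

Let $g=\sum_if_{\cO_i}$. We call $x$ a \textit{broad point} if
\[
\max_i|f_{\cO_i}(x)|\le\tfrac12|g(x)|.
\]
The \textit{broad function} $\mathbf B[g]$ equals $g$ at broad points and $0$ elsewhere. Then
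\begin{equation}\label{split}
\|f_\cJ\|_p\le2\Big(\sum_i\|f_{\cO_i}\|_p^p\Big)^{1/p}+\|\mathbf B[g]\|_p+\sum_i\|f_{\cW_i}\|_p.
\end{equation}
Property (b) is the separation between different strips, and it yields a bilinear estimate.

\begin{lem}\label{lem:broad}
If $m(\cJ)\le1$, then
\[
\|\mathbf B[g]\|_p^p\lesssim K^{p+2}u^{-p}D_p(\cJ)^{p-2}\max_i\Big\|\sum_{\gen I=z_i}|f_{\cO_i(I)}|^2\Big\|_{p/2}.
\]
\end{lem}
\begin{proof}
At a broad point at least two of the numbers $|f_{\cO_i}|$ are $\ge|g|/(2K)$. Hence
\[
|\mathbf B[g]|^p\le(2K)^p\sum_{i<j}|f_{\cO_i}|^2|f_{\cO_j}|^{p-2}.
\]
By (b) and H\"older's inequality,
\[
|f_{\cO_j}|^{p-2}\le u^{-(p-3)}\sum_{\gen I'=z_i}|f_{\cO_j(I')}|^{p-2},
\]
and the sum has at most $1/u$ nonzero terms. To each term we apply (4) of Proposition \ref{prop:basic}, with $\|f_{\cO_j(I')}\|_p\le D_p(\cJ)$.
\end{proof}

Now assume part (ii) of Theorem \ref{thm:D}, and let $4<p<p_k$. Fix a configuration and put $Q=D_p(\cJ)<\infty$. We shall show that $Q\lesssim1$. Let $u\le1/2$ and
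\[
v=u^{2p(p-2)}.
\]
Take an admissible family with $m(\cJ)=1$. There are at most $1/v$ intervals $J$ with $\|f_J\|_p^2>v$, and they contribute at most $v^{-1/2}$ to $\|f_\cJ\|_p$. We remove these and the intervals with $f_J=0$, and apply the construction above with $\mu=m$.

By (a), the first term of \eqref{split} is at most $2K^{1/p-1/2}Q$. By (b) and Lemmas \ref{lem:sq} and \ref{lem:broad},
\[
\|\mathbf B[g]\|_p^p\lesssim K^{p+2}u^{-p}Q^{p-2}(1+Q^2u^{2p}),
\]
so the second term is $\lesssim K^2(uQ+u^{-1}Q^{1-2/p})$. It remains to treat the wall.

\begin{lem}\label{lem:wall}
There is $c=c(k,p)\in(0,1)$ such that, for each $i$,
\[
\|f_{\cW_i}\|_p\lesssim u^cQ+u^{-1}Q^{1-2/p}.
\]
\end{lem}
\begin{proof}
For $\gen I=z_i$ write $h_I=f_{\cW_i(I)}$ and $m_I=m(\cW_i(I))\le u$. By (c), the intervals with $m_I\le v^2$ contribute at most $(2v)^{1/2}Q$. The others fall into $O(\log(1/u))$ classes on which $(2r)^{-1}<m_I\le r^{-1}$, with $1\le r\le v^{-2}$. We fix one class. It has at most $2r$ members, and $\|h_I\|_p\le Qr^{-1/2}$.

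Each $h_I$ has spectrum in $\theta_C(I)$. Choose a Schwartz function $\phi_I$ with $\|\phi_I\|_1\lesssim1$, spectrum in $\theta_{2C}(I)$, and $h_I=h_I*\phi_I$. By Lemma \ref{lem:sq}, the function $\Phi=\sum_I|h_I|^2*|\phi_I|$ satisfies
\begin{equation}\label{Phi}
\|\Phi\|_{p/2}\lesssim1+Q^2u^{1/(p-2)}.
\end{equation}
Fix $\kappa>0$. For $\lambda>0$ we split $h=\sum_Ih_I$ into
\[
h^\sharp_\lambda=\sum_I(h_I1_{|h_I|>\kappa\lambda})*\phi_I,\qquad
h^\flat_\lambda=\sum_I(h_I1_{|h_I|\le\kappa\lambda})*\phi_I.
\]
By (5) of Proposition \ref{prop:basic} and the Cauchy--Schwarz inequality,
\[
\|h^\sharp_\lambda\|_4^4\lesssim\int\Phi\sum_I(|h_I|^21_{|h_I|>\kappa\lambda})*|\phi_I|.
\]
By part (ii) of Theorem \ref{thm:D} and H\"older's inequality,
\[
\|h^\flat_\lambda\|_{p_k}^{p_k}\lesssim r^{p_k/2-1+\epsilon}\sum_I\int|h_I|^{p_k}1_{|h_I|\le\kappa\lambda}.
\]
We insert these bounds in
\[
\|h\|_p^p\lesssim\int_0^\infty\big(\lambda^{p-5}\|h^\sharp_\lambda\|_4^4+\lambda^{p-p_k-1}\|h^\flat_\lambda\|_{p_k}^{p_k}\big)\,d\lambda
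\]
and integrate in $\lambda$ first. Since $4<p<p_k$, this gives
\[
\|h\|_p^p\lesssim\kappa^{4-p}\|\Phi\|_{p/2}\sum_I\|h_I\|_p^{p-2}+\kappa^{p_k-p}r^{p_k/2-1+\epsilon}\sum_I\|h_I\|_p^p.
\]
Take $\kappa=\tau r^{-1/2}$ with $\tau=u^{1/(2(p-2)^2)}$. Then $\tau^{4-p}\le u^{-1/(2(p-2))}$, and by \eqref{Phi}
\begin{align*}
\|h\|_p^p&\lesssim\tau^{4-p}\|\Phi\|_{p/2}Q^{p-2}+\tau^{p_k-p}r^\epsilon Q^p\\
&\lesssim u^{-1}Q^{p-2}+\big(u^{1/(2(p-2))}+\tau^{p_k-p}v^{-2\epsilon}\big)Q^p.
\end{align*}
If $\epsilon$ is small in terms of $k$ and $p$, the coefficient of $Q^p$ is at most a constant times a positive power of $u$. Summing over the classes proves the lemma.
\end{proof}

Collecting the estimates and taking the supremum over admissible families, we obtain
\[
Q\le\big(2K^{1/p-1/2}+CK^2u^c\big)Q+CK^2u^{-1}Q^{1-2/p}+v^{-1/2}.
\]
Choose first $K$ and then $u$, in terms of $k$ and $p$, so that the first coefficient is at most $1/2$. It follows that $Q\lesssim1$. By (2) of Proposition \ref{prop:basic}, this is part (i) for $4<p<p_k$.

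The case $p=2$ is Plancherel's theorem. The remaining exponents follow by interpolating the operator $(h_J)\mapsto\sum_Jh_J*\phi_J$ from $\ell^2(L^p)$ to $L^p$, where $\phi_J$ is a reproducing kernel for $\theta_A(J)$ as above. So only Theorem \ref{thm:crit} is left.

\section{Proof of Theorem \ref{thm:crit}}
We use induction on $k$. For $k=1$ we have $p_1=2$, and part (ii) of Theorem \ref{thm:D} follows from Plancherel's theorem. Let $k\ge2$ and assume part (ii) in all lower dimensions. In this section $p=p_k\ge6$, and we write $D(\cB)$ for $D_p(\cB)$. Suppose, for a contradiction, that
\[
\eta=\limsup_{N\to\infty}\frac{\log D(N)}{\log N}>0.
\]
Then $\eta\le1/2$, and $D(x)\le x^\eta N^{o(1)}$ uniformly for $1\le x\le N$.

Consider configurations $\cJ=\cJ_N$ along a sequence $N\to\infty$. The curve and the generation $n$ may vary with $N$. We call the sequence \textit{critical} if
\[
\#\cJ\le N\qquad\text{and}\qquad D(\cJ)\ge N^{\eta-o(1)}.
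\]
Critical sequences exist, and they satisfy $\#\cJ=N^{1-o(1)}$. If each $\cJ$ is divided into $N^{o(1)}$ parts, then by the triangle inequality some choice of parts is again critical. We pass to subsequences freely.

\subsection{Strip estimate}
We first show that a critical sequence can be found inside the wall. Put $M=2p/\eta$.

\begin{lem}\label{lem:common}
Let $0<\sigma\le1/(2M)$. Every critical sequence has a critical sequence of subsets with the following property. For some generation $b=b(N)\le n$, the subset occupies at most $2N^{M\sigma}$ intervals of generation $b$ and has at most $N^{1-\sigma}$ members in each.
\end{lem}
\begin{proof}
Let $0<\lambda<\sigma$. We use the construction of Section 3 with
\[
\mu(\cB)=\#\cB/N,\qquad u=N^{-\sigma},\qquad v=N^{-M\sigma},\qquad K=\lceil N^\lambda\rceil.
\]
By (b) and the triangle inequality, the last norm in Lemma \ref{lem:broad} is at most $D(vN)^2$. So (a) and \eqref{split} give
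\[
D(\cJ)\le2D(N/K)+CK^2u^{-1}D(vN)^{2/p}D(N)^{1-2/p}+K\max_iD(\cW_i).
\]
The first two terms are at most $N^{\eta-\eta\lambda+o(1)}$ and $N^{\eta+2\lambda-3\sigma+o(1)}$. Both are negligible, so $D(\cW_i)\ge N^{\eta-2\lambda}$ for some $i$ once $N$ is large. We let $\lambda\to0$ slowly and use (c).
\end{proof}

Apply the lemma three times, with $\sigma_3=1/(2M)$, $\sigma_2=\sigma_3/M^2$ and $\sigma_1=\sigma_2/M^2$. Its conclusion passes to subsets, so we obtain one critical sequence and three generations $b_1,b_2,b_3$. Let $\nu(a)$ be the number of occupied intervals of generation $a$. For this sequence, and for any critical sequence of its subsets,
\[
N^{\sigma_j-o(1)}\le\nu(b_j)\le2N^{M\sigma_j}.
\]
In particular $b_1<b_2<b_3$ for large $N$. Also $\Lambda=b_3-b_1$ tends to infinity, since $\nu(b_3)\le2^\Lambda\nu(b_1)$.

Next we make the branching uniform. Let $q=\lfloor\sqrt{\log N}\rfloor$. We call $b_2$ and the numbers $b_1+\lfloor j\Lambda/q\rfloor$, $0\le j\le q$, the \textit{marked} generations. Sort the intervals of the largest marked generation according to the dyadic size of their number of members. Inside each resulting part of $\cJ$ do the same for the next smaller marked generation, and so on. A later step never divides an interval sorted earlier. We get $(C\log N)^{q+2}=N^{o(1)}$ parts, and we keep a critical one, still denoted by $\cJ$. Now every occupied interval of a marked generation $a$ contains $\sim\#\cJ/\nu(a)$ members.

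We may assume that $\nu(b_j)=N^{h_j+o(1)}$, where
\begin{equation}\label{hs}
0<h_1<h_2\le h_3/M,\qquad h_3\le1/2.
\end{equation}
For $0\le t\le1$ let $a(t)$ be the largest marked generation not exceeding $b_1+t\Lambda$. Thus $a(t)=b_1+(t+o(1))\Lambda$. By Helly's selection theorem we may assume that
\[
F(t)=\lim_{N\to\infty}\frac{\log\nu(a(t))}{\log N}
\]
exists for all $t$. The function $F$ is nondecreasing, $F(0)=h_1$ and $F(1)=h_3$. For fixed $t\le t'$, uniformity shows that every $I$ of generation $a(t)$ satisfies
\begin{equation}\label{count}
\begin{gathered}
\#\cJ(I)\le N^{1-F(t)+o(1)},\\
\#\{I'\subset I:I'\text{ occupied},\ \gen I'=a(t')\}\le N^{F(t')-F(t)+o(1)}.
\end{gathered}
\end{equation}
By (1) and (2) of Proposition \ref{prop:basic}, $D(\cJ)\lesssim D(\nu(a))\max_{\gen I=a}D(\cJ(I))$. Hence for each fixed $t$ there is an interval $I_0$ with
\begin{equation}\label{root}
\gen I_0=a(t),\qquad D(\cJ(I_0))\ge N^{\eta(1-F(t))-o(1)}.
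\end{equation}

\subsection{Wall estimate}
The lemmas of this subsection hold for any configuration with $\#\cJ\le N$. We write $f_I=f_{\cJ(I)}$ and $m_I=m(\cJ(I))$.

\subsubsection{Estimate when the branching pauses}
Let $c_1=1/(2(p-2))$.

\begin{lem}\label{lem:gap}
Let $\gen I_0=a_0$ and $a_0+kb\le n$. Suppose that $I_0$ contains at most $r$ occupied intervals of generation $a_0+b$. Suppose that each of these contains at most $N_1$ members of $\cJ$ and at most $T$ occupied intervals of generation $a_0+kb$. Then
\[
D(\cJ(I_0))\lesssim T^{1/2}\log(2r)\max_{1\le r'\le r}D(r')\big(1+(r')^{-c_1}D(N_1)\big).
\]
\end{lem}
\begin{proof}
Normalize $m_{I_0}=1$. The intervals $I$ of generation $a_0+b$ with $m_I<r^{-2}$ contribute at most $D(N_1)$, by the triangle inequality. The others form $O(\log(2r))$ classes on which $m_I$ varies by a factor at most $2$. Fix a class with $r'$ members, so that $m_I\le2/r'$ on it. Let $h$ be the sum of its $f_I$, and let $I_1$ run over the subintervals of generation $a_0+kb$ of its members. We claim that
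\begin{equation}\label{revsq}
\|h\|_p^2\lesssim TD(r')^2\Big\|\sum_{I_1}|f_{I_1}|^2\Big\|_{p/2}.
\end{equation}
Given this, the lemma follows from Lemma \ref{lem:sq}.

To prove \eqref{revsq} we rescale $I_0$ to $[0,1)$. Put
\[
\|h\|_{s,x}=\Big(\int|h(x+2^{kb}y)\psi(y)|^s\,dy\Big)^{1/s}.
\]
The cutoff enlarges spectra by $2^{-kb}=|I|^k$, so (1) and (2) of Proposition \ref{prop:basic} give
\[
\|h\|_{p,x}^2\lesssim D(r')^2\sum_I\|f_I\|_{p,x}^2\le TD(r')^2\sum_{I_1}\|f_{I_1}\|_{p,x}^2.
\]
The spectrum of $f_{I_1}$ has diameter $O(2^{-kb})$. Hence $\|f_{I_1}\|_{p,x}\lesssim\|f_{I_1}\|_{2,x}$ by Bernstein's inequality. Taking the $L^{p/2}$ norm in $x$ and using Young's inequality, we get \eqref{revsq}.
\end{proof}

\subsubsection{Estimate when the branching continues}
For disjoint dyadic intervals $I,I'$ of generation at most $n$ and $0\le l\le k-1$, let $B_l(I,I')$ be the least constant such that
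\[
\int|f_I|^{p_l}|f_{I'}|^{p-p_l}\le B_l(I,I')^p\,m_I^{p_l/2}m_{I'}^{(p-p_l)/2}
\]
for all admissible families. Here $p_0=0$. H\"older's inequality gives
\begin{equation}\label{H1}
B_l(I,I')\le D(\cJ(I))^{p_l/p}D(\cJ(I'))^{1-p_l/p}.
\end{equation}
For $l\ge1$ we have $(k-l+1)p_l=(p-p_{k-l})+(k-l)p_{l-1}$, so it also gives
\begin{equation}\label{H2}
B_l(I,I')\le B_{k-l}(I',I)^{\frac1{k-l+1}}B_{l-1}(I,I')^{\frac{k-l}{k-l+1}}.
\end{equation}

We say that $I$ and $I'$ are \textit{$a$-separated} if they lie in an interval $R\subset[0,1]$ of length $2^{-a}$, if $\dist(I,I')\ge|R|/6$, and if rescaling $R$ to $[0,1]$ takes both to dyadic intervals. This property passes to dyadic subintervals. The next lemma is a form of the broad-narrow decomposition of \cite{BG}.

\begin{lem}\label{lem:bil}
Let $\gen I_0=a_0\le a_1\le a_2\le n$, and suppose that $I_0$ contains at most $r$ occupied intervals of generation $a_2$. Then
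\[
D(\cJ(I_0))\lesssim\max_{\gen U=a_1}D(\cJ(U))+r^2\max B_1(I,I').
\]
The last maximum is over $I,I'\subset I_0$ of generation $a_2$ which are $a$-separated for some integer $a\in[a_0,a_1]$.
\end{lem}
\begin{proof}
At a given point choose $U^*\subset I_0$ of generation $a_1$ with $|f_{U^*}|$ maximal. It and its neighbours contribute at most $3|f_{U^*}|$. Every other $U$ of that generation has $\dist(U,U^*)\ge2^{-a_1}$ and $|f_U|^p\le|f_U|^2|f_{U^*}|^{p-2}$. Splitting $U$ and $U^*$ into intervals of generation $a_2$, we find
\[
|f_{I_0}|^p\lesssim\sum_U|f_U|^p+r^{2p}\sum_{\dist(I,I')\ge2^{-a_1}}|f_I|^2|f_{I'}|^{p-2}.
\]
For such a pair define $a$ by $2^{-a-1}<\diam(I\cup I')\le2^{-a}$. Then $a_0\le a\le a_1$ and $\dist(I,I')\ge\diam(I\cup I')/3$. We can choose $R$ with endpoints in $2^{-a_2}\mathbb Z$, so the pair is $a$-separated. Now integrate.
\end{proof}

The following two lemmas follow \cite{GLYZ}. We give the proofs because all losses must depend on $N$ alone.

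\begin{lem}\label{lem:lower}
Let $1\le l\le k-1$, let $I,I'$ be $a$-separated, and let $\gen I'=a+\beta$. If $\alpha$ is an integer with $\gen I\le a+\alpha\le n$ and $l\alpha\le(k-l+1)(\beta+1)$, then
\[
B_l(I,I')\lesssim N^\epsilon\max_{I_1\subset I,\ \gen I_1=a+\alpha}B_l(I_1,I').
\]
\end{lem}
\begin{proof}
Rescale $R$ to $[0,1]$. The curve, still called $\gamma$, is within $O(c_0)$ of $\Gamma$. The intervals $I_1$ have length $\rho=2^{-\alpha}$, and $|I'|^{k-l+1}\lesssim\rho^l$. Let $t'=t_{I'}$, let $H$ be the orthogonal complement of $\gamma'(t'),\dots,\gamma^{(k-l)}(t')$, and let $\pi$ be the orthogonal projection onto $H$. Thus $\dim H=l$.

If $t\ne t'$, the vectors $\Gamma'(t),\dots,\Gamma^{(l)}(t),\Gamma'(t'),\dots,\Gamma^{(k-l)}(t')$ are independent, because a nonzero polynomial of degree at most $k-1$ cannot have $k$ zeros. By compactness, and since $c_0$ is small, the corresponding determinant for $\gamma$ has absolute value $\gtrsim1$ when $|t-t'|\ge1/10$. Now $I$ lies in a dyadic interval of length at least $1/16$ at distance at least $1/10$ from $t'$. On that interval $\pi\gamma$ is an affine reparametrization of a curve in $\cG_l(C)$.

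Let $W=|f_{I'}|^{p-p_l}*\omega_{L_{I'}}$. For $y\in H$ we have $|L_{I'}^Ty|\lesssim|I'|^{k-l+1}|y|\lesssim\rho^l|y|$. With $\psi$ defined on $H$, put
\[
[h]_x=\Big(\int_H|h(x+\rho^{-l}y)\psi(y)|^{p_l}\,dy\Big)^{1/p_l}.
\]
By (3) of Proposition \ref{prop:basic}, $|f_{I'}|^{p-p_l}\lesssim W$ and
\begin{equation}\label{loc}
\int[h]_x^{p_l}W(x)\,dx\sim\int|h|^{p_l}W.
\end{equation}
The function $y\mapsto f_{I_1}(x+y)\psi(\rho^ly)$ on $H$ has spectrum in $\pi\theta_C(I_1)+B(0,\rho^l)$. By (1) of Proposition \ref{prop:basic} in dimension $l$, this lies in a box $\theta_{C'}(I_1)$ of the curve $\pi\gamma$. At most $N$ of these functions are nonzero. So the induction hypothesis on the dimension gives
\[
[f_I]_x\lesssim N^\epsilon\Big(\sum_{I_1}[f_{I_1}]_x^2\Big)^{1/2}.
\]
By \eqref{loc} and Minkowski's inequality,
\[
\Big(\int|f_I|^{p_l}W\Big)^{2/p_l}\lesssim N^{2\epsilon}\sum_{I_1}\Big(\int|f_{I_1}|^{p_l}W\Big)^{2/p_l}.
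\]
Finally, $W$ is an average of translates of $|f_{I'}|^{p-p_l}$, and translating the $f_J$ with $J\subset I'$ preserves admissibility and $m_{I'}$. Hence the last integral is $\lesssim B_l(I_1,I')^pm_{I_1}^{p_l/2}m_{I'}^{(p-p_l)/2}$, and the lemma follows.
\end{proof}

\begin{lem}\label{lem:iter}
For every $E\ge1$ there is an integer $S=S(E,k)$ with the following property. Let $I,I'$ be $a$-separated intervals of generation $a+b$, where $b\ge1$ and $a+Sb\le n$. Suppose that, for some $Y,Z\ge1$,
\[
D(\cJ(U))\le ZY^{-\beta/b}\quad\text{if }U\subset I\cup I',\ \gen U=a+\beta,\ b\le\beta\le Sb.
\]
Then $B_1(I,I')\le C_{E,\epsilon}N^\epsilon ZY^{-E}$.
\end{lem}
\begin{proof}
Put $e_0^{(j)}=1$ for all $j\ge0$. For $1\le l\le k-1$ put $e_l^{(0)}=0$ and
\begin{equation}\label{rec}
e_l^{(j)}=\frac1l\,e_{k-l}^{(j-1)}+\frac{k-l}{k-l+1}\,e_{l-1}^{(j-1)}.
\end{equation}
These numbers are nondecreasing in $j$. When \eqref{rec} is summed over $l$, each $e_i^{(j-1)}$ with $i\ge1$ gets the coefficient $\frac1{k-i}+\frac{k-i-1}{k-i}=1$. Thus $\sum_{l\ge1}e_l^{(j)}=j(k-1)/k$. Since $e_l^{(j)}\ge\frac12e_{l-1}^{(j-1)}$ and $e_1^{(j)}\ge e_{k-1}^{(j-1)}$, it follows that $e_1^{(j)}\to\infty$. Choose $j_0$ with $e_1^{(j_0)}\ge2E$, and let $S=k^{j_0}$.

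We claim that for $0\le j\le j_0$ and every $\epsilon>0$,
\begin{equation}\label{claim}
B_l(U,U')\le C_{j,\epsilon}N^\epsilon ZY^{-e_l^{(j)}\beta/(2b)}.
\end{equation}
Here $\beta\in[b,k^{-j}Sb]$ is real, one of $U,U'$ lies in $I$ and the other in $I'$, $\gen U'=a+\lfloor\beta\rfloor$, and, if $l\ge1$,
\[
\gen U\le a+\alpha,\qquad\alpha=(k-l+1)\beta/l.
\]
The lemma is the case $j=j_0$, $l=1$, $\beta=b$.

If $l=0$ or $j=0$, then \eqref{claim} follows from \eqref{H1} and the hypothesis. Otherwise, note that $b\le\alpha\le k\beta$. By Lemma \ref{lem:lower} we may replace $U$ by a subinterval $U_1$ of generation $a+\lfloor\alpha\rfloor$. Then we use \eqref{H2}. The claim for $j-1$ applies to $B_{k-l}(U',U_1)$ with parameter $\alpha$, because $\beta\le(l+1)\alpha/(k-l)$. It applies to $B_{l-1}(U_1,U')$ with parameter $\beta$, because $\alpha\le(k-l+2)\beta/(l-1)$ if $l\ge2$. By \eqref{rec},
\[
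\frac{\alpha}{k-l+1}\,e_{k-l}^{(j-1)}+\frac{(k-l)\beta}{k-l+1}\,e_{l-1}^{(j-1)}=\beta e_l^{(j)},
\]
which proves \eqref{claim} by induction on $j$.
\end{proof}

\subsection{Conclusion}
We return to the critical sequence constructed in Section 4.1. After passing to a subsequence, one of three cases occurs.

\smallskip
\noindent\textit{Case 1: $b_3-b_2\le b_2-b_1$.}
Apply Lemma \ref{lem:bil} with $I_0=[0,1)$, $a_1=b_1$ and $a_2=b_2$. For $a\le b_1$ we have $b_3-a\le2(b_2-a)$. So Lemma \ref{lem:lower} with $l=1$ allows us to replace $I$ by an interval of generation $b_3$. By \eqref{H1} and \eqref{count},
\[
D(\cJ)\le N^{\eta(1-h_1)+o(1)}+N^{\eta+2h_2-2\eta h_3/p+o(1)}.
\]
By \eqref{hs}, $2\eta h_3/p=4h_3/M\ge4h_2$. Both exponents are therefore less than $\eta$, which contradicts criticality.

\smallskip
In the remaining cases $b_3-b_2>b_2-b_1$. Then $a(1/2)\ge b_2$, and so
\[
F(0)<F(1/2)\le F(1)\le1/2.
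\]

\noindent\textit{Case 2: $F$ is constant on a nondegenerate subinterval of $[1/2,1]$.}
Let $h$ be its value there, and let $t_*=\inf\{t:F(t)=h\}$. Then $F=h$ on some interval $(t_*,t^*]$ with $t^*>t_*$. Take $t_0=0$ if $t_*=0$ and $t_0<t_*$ otherwise, and take $t_1>t_*$. We choose them so close to $t_*$ that
\[
t_0+k(t_1-t_0)<t^*.
\]
Note that $F(t_0)<h\le1/2$. Let $I_0$ be given by \eqref{root} at $t_0$, and put $a_0=a(t_0)$ and $b=a(t_1)-a_0$. For large $N$ we have $a_0+kb\le a(t^*)$. By \eqref{count}, Lemma \ref{lem:gap} applies with
\[
r=N^{h-F(t_0)+o(1)},\qquad N_1=N^{1-h+o(1)},\qquad T=N^{o(1)}.
\]
It gives
\[
D(\cJ(I_0))\le N^{o(1)}\big(r^\eta+r^{\max(\eta-c_1,0)}N_1^\eta\big).
\]
On the other hand $D(\cJ(I_0))\ge(rN_1)^\eta N^{-o(1)}$ by \eqref{root}. As $r$ and $N_1$ are positive powers of $N$, this is a contradiction.

\smallskip
\noindent\textit{Case 3: $F$ is strictly increasing on $[1/2,1]$.}
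Let $S$ be given by Lemma \ref{lem:iter} for $E=30/\eta$. By Lebesgue's theorem $F$ has a finite derivative at some $t_0\in(1/2,1)$. Put
\[
G(x)=\frac{F(t_0+x)-F(t_0)}x>0,\qquad x^*=\frac{1-t_0}{S+1}.
\]
There is $x_0\in(0,x^*]$ such that
\begin{equation}\label{slope}
G(x)\ge G(x_0)/2\qquad\text{for }x_0\le x\le Sx_0.
\end{equation}
If $F'(t_0)>0$, any small $x_0$ will do. Suppose that $F'(t_0)=0$ and that no such $x_0$ exists. Then from any $x\le x^*$ we can move to a point of $[x,Sx]$ where $G$ is less than half as large. Since $G$ is bounded away from zero on $[x,Sx^*]$, finitely many moves bring us into $[x^*,Sx^*]$. Thus $G(x)\ge\inf_{[x^*,Sx^*]}G>0$ for all small $x$, contrary to $F'(t_0)=0$.

Let $I_0$ be given by \eqref{root} at $t_0$, and let $d=F(t_0+x_0)-F(t_0)>0$. We apply Lemma \ref{lem:bil} with
\[
a_0=a(t_0),\qquad a_1=a(t_0+x_0/2),\qquad a_2=a(t_0+x_0).
\]
By \eqref{count},
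\begin{equation}\label{last}
D(\cJ(I_0))\le N^{\eta(1-F(t_0+x_0/2))+o(1)}+N^{2d+o(1)}\max B_1(I,I').
\end{equation}
Consider an $a$-separated pair in the maximum, and put $b=a_2-a$. Then
\[
(1/2+o(1))x_0\Lambda\le b\le(1+o(1))x_0\Lambda,
\]
and for large $N$ we have $a+Sb<a(t_0+(S+1)x_0)\le n$. Given an integer $\beta\in[b,Sb]$, choose $j\in\{1,\dots,S\}$ with
\[
a(t_0+jx_0)\le a+\beta<a(t_0+(j+1)x_0).
\]
Then $\beta\le(j+1+o(1))x_0\Lambda\le5jb$. Also $F(t_0+jx_0)\ge F(t_0)+jd/2$ by \eqref{slope}. So \eqref{count} shows that the hypothesis of Lemma \ref{lem:iter} holds with
\[
Z=N^{\eta(1-F(t_0))+o(1)},\qquad Y=N^{\eta d/10}.
\]
Only finitely many values of $t$ are involved, so the $o(1)$ terms are uniform in the pair and in $\beta$. We conclude that
\[
B_1(I,I')\le N^{\eta(1-F(t_0))-3d+o(1)}.
\]
Since $F(t_0+x_0/2)>F(t_0)$ and $d>0$, both terms in \eqref{last} are smaller than $N^{\eta(1-F(t_0))}$ by a fixed power of $N$. This contradicts \eqref{root}.

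\smallskip
Hence $\eta=0$. This proves Theorem \ref{thm:crit}, and with it Theorems \ref{thm:D} and \ref{thm:V}.\qed

\section{Appendix}
\subsection{Proof of Proposition \ref{prop:basic}}
For (1), apply the map $\zeta\mapsto L_I^{-1}(\zeta-\gamma(t_I))$. It takes $\theta_A(J)$ to a box of $\gamma_I$, which lies in a ball $B(0,C)$ by \eqref{resc}. Also $L_I^{-1}B(0,A|I|^k)\subset B(0,C)$.

For (2), let $d=d(k,A)$ be a large integer. If the generation of $\cJ$ is at most $2d$, the triangle inequality suffices. Otherwise we may restrict, at a cost $2^{d/2}$, to one interval $R$ of generation $d$ and rescale it. By \eqref{resc} the new curve $\gamma$ is a model curve. Let $J^+$ be the dyadic ancestor of $J$ of length $2^d|J|$. Then
\[
L_{J^+}^{-1}\big(\theta_A(J)-\gamma(t_{J^+})\big)\subset\gamma_{J^+}([0,1])+B(0,CA2^{-d})\subset[-2,2]^k,
\]
because $\gamma_{J^+}$ is within $O(c_0)$ of $\Gamma$. So the sums $\sum_{J\subset J^+}f_J$ form an admissible family. There are at most $\#\cJ$ of them, and each has at most $2^d$ terms. This gives (2).

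For (3), note first that $\omega$ exists: convolve $(1+|x|)^{-k-1}$ with $|\psi(x/2)|^2$. We have $h=h*\phi$ for a kernel with $|\phi|\lesssim\omega_L$, so $|h|^q\lesssim W$ by Jensen's inequality. The second bound follows from $\omega(x+y)\lesssim(1+|y|)^{k+1}\omega(x)$.

For (4), use (3) with $q=p-2$ and $L=2^{-b}\mathrm{Id}$. The weight $W$ has spectrum in $B(0,2^{-b})$. Hence $\int f_{\cB(I)}\overline{f_{\cB(I_1)}}\,W=0$ for $I,I_1$ of generation $b$, unless $\dist(I,I_1)\lesssim2^{-b}$. Therefore $\int|f_\cB|^2W\lesssim\int\sum_I|f_{\cB(I)}|^2W$. We finish by H\"older's inequality and $\|W\|_{p/(p-2)}\lesssim\|h\|_p^{p-2}$.

For (5), let $\rho=2^{-b}$. The curve $(\gamma_1,\gamma_2)$ lies on the graph of a function $P:\R\to\R$ with $P''\sim1$. A point $\zeta\in\theta_A(I)$ satisfies $\zeta_1=\gamma_1(t_I)+O(\rho)$ and $\zeta_2=P(\zeta_1)+O(\rho^2)$. Suppose that two pairs of such points have the same sum. Write their first coordinates as $x\pm y$ and $x\pm y'$ with $y,y'\ge0$. Then
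\[
|y^2-(y')^2|\sim|P(x+y)+P(x-y)-P(x+y')-P(x-y')|\lesssim\rho^2,
\]
so $|y-y'|\lesssim\rho$. Thus the sets $\theta_A(I)+\theta_A(I')$ have bounded overlap. By Plancherel's theorem,
\[
\Big\|\sum_Ih_I\Big\|_4^4=\Big\|\sum_{I,I'}h_Ih_{I'}\Big\|_2^2\lesssim\sum_{I,I'}\|h_Ih_{I'}\|_2^2,
\]
which is (5).\qed

\end{document}
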